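\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\GR{\mathcal G}
\newcommand\HR{\mathcal H}
\newcommand\KR{\mathcal K}
\newcommand\LR{\mathcal L}
\newcommand\PR{\mathcal P}
\newcommand\DR{\mathcal D}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\one{\mathbf 1}
\newcommand\EG{\underline{E}\mathcal G}
\newcommand\Ktop{K^{\rm top}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\fa{\mathfrak a}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fn{\mathfrak n}
\newcommand\fp{\mathfrak p}
\newcommand\fs{\mathfrak s}
\newcommand\tP{\widetilde P}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
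\newtheorem{dfn}[teo]{Definition}
\newtheorem{example}[teo]{Example}

\begin{document}

\title{The Baum--Connes conjecture for families of Lie groups\\
and for Lie groupoids with nuclear $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\GR$ be a Hausdorff Lie groupoid whose reduced $C^*$-algebra is
nuclear. We prove that $\GR$ satisfies the Baum--Connes conjecture,
with an arbitrary Dixmier--Douady twist, and that $C^*_r(\GR)$
satisfies the universal coefficient theorem. The hypothesis holds for
every smooth family of connected Lie groups, locally trivial or not,
and for every real algebraic Lie groupoid. In particular, we determine
the group in which the indices of gauge-invariant elliptic families
lie, for arbitrary connected gauge groups. An example shows that the
Baum--Connes statement is false for groupoids that are only
longitudinally smooth.
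\end{abstract}

\tableofcontents

\section*{Introduction}

An elliptic family that commutes with a family of Lie groups
$\GR\to B$ has an index in $K_0(C^*_r(\GR))$. The index theory of such
{\em gauge-invariant operators} therefore requires a topological
description of this group. Nistor \cite{Nistor} gave one for simply
connected solvable fibers. Nistor and Troitsky \cite{NT} treated
compact fibers, where the answer is a twisted $K$-theory group, and
suggested that families of arbitrary connected groups can be reduced
to these two cases. The difficulty is that a general family is neither
locally trivial nor amenable. For instance, the de Sitter, Poincar\'e,
and anti-de Sitter groups
$$
 SO_0(4,1),\qquad \RR^4\rtimes SO_0(3,1),\qquad SO_0(3,2)
$$
are the fibers over $t>0$, $t=0$, and $t<0$ of one smooth family (see
\cite{BHS}). Their maximal compact subgroups have dimensions $6$, $3$,
and $4$, and the last group has property (T).

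A family of Lie groups is a Lie groupoid whose orbits are points. For
any Lie groupoid, the expected description is given by the
Baum--Connes assembly map
\begin{equation}\label{eq.mu}
 \mu:\Ktop_*(\GR;A)\longrightarrow K_*(A\rtimes_r\GR).
\end{equation}
Two general theorems on this map are relevant here. Tu \cite{Tu2},
extending work of Higson and Kasparov \cite{HK}, proved that $\mu$ is
bijective for amenable, and more generally a-T-menable, groupoids.
Chabert, Echterhoff, and Nest \cite{CEN}, building on Lafforgue's work
\cite{Lafforgue}, proved that it is bijective for almost connected
groups when $A$ is the algebra of compact operators. Neither theorem
covers the family above. Nor can one simply argue fiber by fiber:
Higson, Lafforgue, and Skandalis \cite{HLS} found bundles of groups
for which the conjecture fails although it holds for every fiber.
Counterexamples among discrete groups have also been announced
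recently \cite{OpenAI}.

Our main result, Theorem \ref{thm.main}, is that {\em the map
\eqref{eq.mu} is an isomorphism for every Hausdorff Lie groupoid whose
reduced $C^*$-algebra is nuclear.} The coefficients $A$ may be
trivial, or given by any equivariant Dixmier--Douady bundle, or by any
algebra on which the identity components of the isotropy groups act
trivially. We also prove that $C^*_r(\GR)$ satisfies the universal
coefficient theorem (UCT). Nuclearity means that the orbit relation
and the component groups of the isotropy groups are amenable
(Proposition \ref{prop.nuclear}). It places no restriction on the
identity components. The theorem thus applies to all smooth families
of almost connected Lie groups and to all real algebraic Lie
groupoids. If a family has a sub-bundle of maximal compact subgroups,
its $K$-theory reduces to the gauge-equivariant $K$-theory of that
sub-bundle (Theorem \ref{thm.family}). The proof uses the theorems of
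\cite{Tu2} and \cite{CEN}. We make no claim for arbitrary
coefficients.

There are two main steps. The first is to exclude the failure of
exactness on which the examples of \cite{HLS} rest. We show that the
way in which the anchor map degenerates near a point is never
invariant under a semisimple subalgebra of the isotropy algebra at
that point. This produces an amenable action of $\GR$ on a fiberwise
compact space. Smoothness in the directions transverse to the orbits
is essential here, and without it the theorem is false (Example
\ref{ex.counter}).

The second step treats a stratum on which the isotropy Lie algebra is
constant. One would like to divide by the identity components of the
isotropy groups and apply Tu's theorem, but the quotient need not be
Hausdorff. We instead transfer the problem to an algebraic group of
Lie algebra automorphisms. There we prove a version of the
Connes--Kasparov isomorphism in which the coefficient algebra is
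arbitrary, provided that a cocompact normal subgroup acts on it by
inner automorphisms.

{\em Throughout the paper, Lie groupoids are Hausdorff and second
countable, and coefficient algebras are separable.}

The paper is organized as follows. In Section \ref{S.pieces} we
stratify a Lie groupoid and characterize nuclearity. Section
\ref{S.exact} proves exactness. In Section \ref{S.Euler} we define
obstruction groups whose vanishing implies that $\mu$ is bijective.
Section \ref{S.inner} deals with inner actions of Lie groups. The main
theorem is proved in Section \ref{S.main}, and Section \ref{S.fam}
contains the applications and the counterexample. The results that we
quote on amenability and on $KK$-theory are stated in the Appendix.

\section{Transversals and the nuclearity condition\label{S.pieces}}

Let $\GR$ be a Lie groupoid with units $M$, domain map $d$, and range
map $r$. We write $\GR_x=d^{-1}(x)$ and
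$\GR|_F=d^{-1}(F)\cap r^{-1}(F)$. The isotropy group at $x$ is denoted
$\GR(x)$ and its identity component $N_x$. If $A$ is a $\GR$-algebra
and $F$ is locally closed, then $A_F$ is the restriction of $A$ to
$F$. An {\em algebra over} a $\GR$-space $Z$ is a
$\GR\ltimes Z$-algebra. It is {\em proper} if $Z$ is a proper
$\GR$-space. All $\GR$-spaces are locally compact, Hausdorff, and
second countable.

\begin{dfn}
A {\em piece} of $\GR$ consists of the following data.
\begin{enumerate}
\item A submanifold $\Sigma\subset M$ transverse to the orbits,
identified with an open subset of a vector space $V$, and a
trivialization $\Sigma\times\fa$ of the Lie algebroid of
$\GR|_\Sigma$ as a vector bundle.
\item A non-empty, closed, $\GR|_\Sigma$-invariant set
$T\subset\Sigma$ such that the anchor $\rho_y:\fa\to V$ vanishes for
all $y\in T$.
\end{enumerate}
We denote the piece by $T$ and its saturation in $M$ by $[T]$, and we
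put $\HR=\GR|_T$.
\end{dfn}

The set $[T]$ is locally closed, and $\GR|_{[T]}$ is equivalent to
$\HR$. Since $r$ is locally constant on each $\HR_y$, the orbits of
$\HR$ are countable, and $N=\bigcup_{y\in T}N_y$ is an open normal
subgroupoid. The quotient $\Gamma_T=\HR/N$ is an \'etale groupoid,
possibly not Hausdorff. We use it only as a Borel groupoid.

\begin{lem}\label{lem.pieces}
Every non-empty, locally closed, invariant set $F\subset M$ has a
relatively open subset of the form $[T]$. The manifold $M$ is a
countable disjoint union of sets of the form $[T]$.
\end{lem}

\begin{proof}
Choose $x\in F$ whose orbit has maximal dimension. Let $\Sigma$ be a
small disc through $x$ complementary to that orbit, and put
$T=\Sigma\cap F$. The orbit of any $y\in T$ is transverse to $\Sigma$,
hence complementary to it by maximality. So $\rho_y=0$. The second
statement follows by transfinite induction, since a strictly
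increasing well-ordered family of open subsets of $M$ is countable.
\end{proof}

We call the orbit relation of $\GR$ {\em amenable} if its restriction
to every Borel set that meets each orbit in a countable set is
measurewise amenable. This holds, for example, if the orbits are
locally closed.

\begin{prop}\label{prop.nuclear}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $C^*_r(\GR)$ is nuclear.
\item[(ii)] The orbit relation and all the groups $\GR(x)/N_x$ are
amenable.
\item[(iii)] $\Gamma_T$ is measurewise amenable for every piece $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Conditions (ii) and (iii) are equivalent by Lemma \ref{lem.pieces} and
Theorem \ref{A.amen}(a),(b).

Assume (iii). Disintegrate a representation $\pi$ of $C^*(\HR)$ over a
quasi-invariant measure $\nu$ on $T$. The algebra
$\int^\oplus\pi(N_y)'\,d\nu(y)$ is injective, because each $N_y$ is
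connected \cite{Connes}. The commutant of $\pi$ consists of its
$\Gamma_T$-invariant elements. An invariant mean for $\Gamma_T$ gives
a conditional expectation onto these elements, so the commutant is
injective. Hence $C^*(\HR)$ is nuclear. By the proof of Lemma
\ref{lem.pieces}, $C^*(\GR)$ has a composition series whose
subquotients are Morita equivalent to such algebras. This gives (i).

Assume (i). Then $C^*_r(\HR)$ is nuclear. Let $\nu$ be a
quasi-invariant measure on $T$. We may assume that the semisimple
quotients of the isotropy Lie algebras are almost all isomorphic to
one algebra $\fs$. A Borel choice of isomorphisms gives a cocycle
$\HR\to\Aut(\fs)$. Let $X$ be the manifold of minimal parabolic
subalgebras of $\fs$. The group $N_y$ acts transitively on $X$, with
an amenable stabilizer $B_y$, and it acts irreducibly on $L^2(X)$
\cite{Kostant}. Since $B_y$ is amenable, the representation of $\HR$
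on
$$
 \int^\oplus L^2(\HR_y/B_y)\,d\nu(y)
 =\int^\oplus \ell^2((\Gamma_T)_y)\otimes L^2(X)\,d\nu(y)
$$
factors through $C^*_r(\HR)$. In it, the open subgroupoid $N$
generates $L^\infty(T,\nu)\,\overline\otimes\,\mathcal B(L^2(X))$.
Therefore $\HR$ generates
$W^*(\Gamma_T,\nu)\,\overline\otimes\,\mathcal B(L^2(X))$. This
algebra must be injective, and (iii) follows from Theorem
\ref{A.amen}(f).
\end{proof}

\section{Degenerations of the anchor and exactness\label{S.exact}}

Fix a piece $T\subset\Sigma$ and put $\LR=\GR|_\Sigma$. We first
recall the quasi-actions of $\LR$ on $\fa$ and $V$ (see \cite{AC}).
Choose a smooth splitting $\sigma_h:V\to T_h\LR$ of the differential
of $d$. Using the product of the groupoid $T\LR$, set
$$
 a_hX=\sigma_h(\rho_{d(h)} X)\cdot X\cdot 0_{h^{-1}},\qquad
 b_h=r_*\circ\sigma_h .
$$
Then $\rho_{r(h)}a_h=b_h\rho_{d(h)}$, and $a_h=\Ad_h$ on the isotropy
algebra $\ker\rho_{d(h)}$. The pair $c(h)=(a_h,b_h)$ is continuous in
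$h\in\LR$. On $\HR$ it is independent of $\sigma$ and defines a
homomorphism $\HR\to GL(\fa)\times GL(V)$. In particular, $c(h)$ is
invertible on an open neighborhood $\mathcal U$ of $\HR$ in $\LR$.

Regard elements of $\fa$ as constant sections of the Lie algebroid.
Let $[X,Y]_y$ be minus the value at $y$ of their algebroid bracket
(defined by right-invariant vector fields), and let $\tau_y(X)$ be the
derivative at $y$ of the map $z\mapsto\rho_zX$. Since the anchor
preserves brackets,
\begin{equation}\label{eq.cocycle}
 \rho_y[X,Y]_y=\tau_y(X)\rho_yY-\tau_y(Y)\rho_yX,\qquad y\in\Sigma .
\end{equation}
For $y\in T$, the space $\fn_y=(\fa,[\ ,\ ]_y)$ is the Lie algebra of
$N_y$, and $(\operatorname{ad},\tau_y)$ is the derivative of
$c|_{N_y}$.

Let $\Omega_0$ be the space of all flags
$F_1\subset\dots\subset F_l\subset\fa$ with $\dim F_i=i$, where
$0\le l\le\dim\fa$. For $1\le k\le\dim\fa$, let $\Omega_k$ be the
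projective space of $\Hom(\Lambda^k\fa,\Lambda^kV)$, with an isolated
point added to represent the zero map. The group
$GL(\fa)\times GL(V)$ acts algebraically on the compact space
$\Omega=\prod_{k\ge0}\Omega_k$. Choose, in any way, a complete flag
$\phi_y$ in $\ker\rho_y$ for each $y\in\Sigma$, and define
$$
 f:\LR\to\Omega,\qquad
 f(g)=\big(\Ad_g\phi_{d(g)},\,[\rho_{r(g)}],\,
 [\Lambda^2\rho_{r(g)}],\dots\big).
$$
Then
\begin{equation}\label{eq.equiv}
 f(hg)=c(h)f(g),\qquad h\in\mathcal U .
\end{equation}

The next lemma is the key point of this section. The idea of rescaling
a small displacement to obtain a cocycle comes from Thurston's
stability theorem \cite{Thurston}.

\begin{lem}\label{lem.key}
Suppose that $r(g_j)\to y\in T$ and $f(g_j)\to\omega$. Then the
stabilizer of $\omega$ in $\fn_y$ is a solvable Lie algebra.
\end{lem}

\begin{proof}
Let $\fl$ be a semisimple subalgebra of the stabilizer. We must show
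that $\fl=0$. Put $y_j=r(g_j)$ and $\rho_j=\rho_{y_j}$. After passing
to a subsequence, all the $\rho_j$ have the same rank $k$. Take
singular value decompositions
$$
 \rho_j=\sum_{i=1}^k s_{ij}\,w_{ij}\otimes u_{ij}^*,\qquad
 s_{1j}\ge\dots\ge s_{kj}>0 .
$$
We may assume that the orthonormal bases $(u_{ij})_i$ of $\fa$ and
$(w_{ij})_i$ of $V$ converge to bases $(u_i)$ and $(w_i)$, and that
all the ratios $s_{i+1,j}/s_{ij}$ converge. Call $p$ a {\em gap} if
$p=0$, or $p=k$, or $s_{p+1,j}/s_{pj}\to0$. Let $\fa_p$ be the span of
the $u_i$ with $i>p$, and $V_p$ the span of the $w_i$ with $i\le p$.
We prove by induction that $\fl\subset\fa_p$ for every gap $p$. This
is clear for $p=0$.

Let $p<q$ be consecutive gaps, and assume that $\fl\subset\fa_p$. For
$p<i\le q$ put $t_i=\lim_j s_{ij}/s_{p+1,j}>0$. Write
$w=w_1\wedge\dots\wedge w_p$ and $u^*=u_1^*\wedge\dots\wedge u_p^*$.
The components of $\omega$ of degrees $p$ (if $p>0$) and $p+1$ are
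$$
 [\,w\otimes u^*\,]\qquad\mbox{and}\qquad
 \Big[\sum_{p<i\le q}t_i\,(w\wedge w_i)\otimes(u^*\wedge u_i^*)\Big].
$$
The first shows that $\fl$ preserves $\fa_p$ and $V_p$. The second
then shows that $\fl$ preserves the line spanned by
$$
 \theta=\sum_{p<i\le q}t_i\,w_i\otimes u_i^*\in\Hom(\fa_p,V/V_p).
$$
Since $\fl=[\fl,\fl]$, the map $\theta$ is equivariant:
$\tau_y(X)\theta Y=\theta[X,Y]$ for $X,Y\in\fl$.

Approximate $X,Y\in\fl$ by vectors $X_j,Y_j$ in the span of the
$u_{ij}$ with $i>p$. Apply \eqref{eq.cocycle} to $X_j,Y_j$ at $y_j$,
divide by $s_{p+1,j}$, and project onto the span of the $w_{ij}$ with
$i>p$. The vectors $\rho_jX_j/s_{p+1,j}$ and $\rho_jY_j/s_{p+1,j}$
converge in $V$ to lifts of $\theta X$ and $\theta Y$. In the limit we
obtain
$$
 \theta[X,Y]=\tau_y(X)\theta Y-\tau_y(Y)\theta X=2\,\theta[X,Y].
$$
Hence $\fl=[\fl,\fl]\subset\ker\theta=\fa_q$, which completes the
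induction.

Thus $\fl\subset\fa_k=\lim\ker\rho_j$. The component of $\omega$ in
$\Omega_0$ is a complete flag in $\fa_k$. A semisimple algebra that
preserves a complete flag acts trivially, so
$\fl=[\fl,\fl]\subset[\fl,\fa_k]=0$.
\end{proof}

A $\GR$-space $Y$ is {\em fiberwise compact} if the map $Y\to M$ is
proper and surjective. A groupoid is {\em exact} if its reduced
crossed product preserves short exact sequences.

\begin{teo}\label{thm.exact}
Suppose that $C^*_r(\GR)$ is nuclear. Then there is a fiberwise
compact $\GR$-space $Y$ such that $\GR\ltimes Y$ is measurewise
amenable. Consequently $\GR$ is exact, and so is $\GR|_T$ for every
piece $T$.
\end{teo}

\begin{proof}
We first work with one piece. Let $(\lambda_y)$ be a smooth right Haar
system on $\LR$. Consider the pairs $(y,m)$, where $y\in\Sigma$ and
$m$ is a Radon measure on $\LR\times\Omega$ whose projection to $\LR$
is $\lambda_y$. With the vague topology and the action by right
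translations, they form a fiberwise compact $\LR$-space. For
$g\in\LR$, let $m_g$ be the image of $\lambda_{r(g)}$ under the
continuous map $h\mapsto(h,f(hg))$. Then $g'm_g=m_{g'g}$. The closure
$Y^T$ of the set of pairs $(r(g),m_g)$ is therefore a fiberwise
compact $\LR$-space.

Let $(y,m)$ be the limit of a sequence $(r(g_j),m_{g_j})$, with
$y\in T$. We may assume that $f(g_j)\to\omega$. A given compact subset
of $\LR$ meets $\LR_{r(g_j)}$ only inside $\mathcal U$ when $j$ is
large. By \eqref{eq.equiv}, $m$ is the image of $\lambda_y$ under
$h\mapsto(h,c(h)\omega)$. This measure determines $\omega$. So the
part of $Y^T$ over $T$ is identified with a closed $\HR$-invariant set
$Z\subset T\times\Omega$, and Lemma \ref{lem.key} applies to all its
points.

We claim that $\HR\ltimes Z$ is measurewise amenable. It maps strongly
surjectively onto $\Gamma_T$, with kernel $N\ltimes Z$. By Proposition
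\ref{prop.nuclear} and Theorem \ref{A.amen}(a),(c), it suffices to
treat each $N_y\ltimes Z_y$. The commutator subgroup of the connected
linear group $c(N_y)$ is the identity component of a real algebraic
group. Its inverse image $N'\subset N_y$ is therefore closed, with
abelian quotient, and has locally closed orbits in $\Omega$. The
kernel of $c|_{N_y}$ is central. So a stabilizer for the action of
$N'$ on $Z_y$ is a central extension of a group with finitely many
components and solvable Lie algebra, and hence is amenable. Now
$N'\ltimes Z_y$ is measurewise amenable by Theorem \ref{A.amen}(b),
and so is $N_y\ltimes Z_y$ by Theorem \ref{A.amen}(c). This proves the
claim.

Transport $Y^T$ to the open saturation $U$ of $\Sigma$, and add one
point over each point of $M\smallsetminus U$. This gives a fiberwise
compact $\GR$-space on which the action is measurewise amenable over
$[T]$. Let $Y$ be the fibered product of these spaces for the
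countably many pieces of Lemma \ref{lem.pieces}. Then $\GR\ltimes Y$
is measurewise amenable by Theorem \ref{A.amen}(a).

Exactness now follows as in \cite{AD}. Let $p:Y\to M$ be the
projection and $I\subset A$ an invariant ideal. The algebra
$A\rtimes_r\GR$ embeds in $p^*A\rtimes_r\GR$. For algebras over $Y$,
the reduced crossed product equals the full one, which is exact. So an
element $a\in A\rtimes_r\GR$ that vanishes in $(A/I)\rtimes_r\GR$ lies
in $p^*I\rtimes_r\GR$. If $(u_j)$ is an approximate unit of $I$, then
$a=\lim u_ja\in I\rtimes_r\GR$. The same argument applies to $\GR|_T$.
\end{proof}

\section{Euler classes and the assembly map\label{S.Euler}}

We now express the bijectivity of $\mu$ in terms of crossed products
alone. The construction is a finite-stage form of the localization
method of Meyer and Nest \cite{MN}; see \cite{BP} for \'etale
groupoids. We work in the triangulated category $KK^\GR$, with the
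maximal tensor product $\otimes$ over $M$ and the unit $\one=C_0(M)$.
Pull-back to a $\GR$-space $Y$ is denoted $p_Y^*$.

\begin{dfn}
An {\em Euler class} is a morphism $e:\one\to C$ that fits into an
exact triangle $\PR\to\one\to C\to\Sigma\PR$ with $\PR$ proper. We
call $\PR$ the {\em fiber} of $e$. A sequence of Euler classes
$e_j:\one\to C_j$ is an {\em Euler sequence} if, for every
$\GR$-compact proper space $Y$, we have $p_Y^*e_j=0$ for all large
$j$.
\end{dfn}

Note that if $p_Y^*e=0$, then $1_B\otimes e=0$ for every algebra $B$
over $Y$.

\begin{lem}\label{lem.product}
Let $e$ and $e'$ be Euler classes with fibers $\PR$ and $\PR'$. Then
$e\otimes e'$ is an Euler class. Its fiber is a cone of a morphism
$\PR\otimes\PR'\to\PR\oplus\PR'$.
\end{lem}

\begin{proof}
Let $\alpha:\PR\to\one$ and $\alpha':\PR'\to\one$ be the given
morphisms. By the octahedral axiom, the fiber of $e\otimes e'$ is also
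the fiber of the composite $C\otimes\PR'\to C\to\Sigma\PR$. The
homotopy push-out of $1\otimes\alpha'$ and $\alpha\otimes1$ is a fiber
of the same composite. So the fiber of $e\otimes e'$ is a cone of
$(1\otimes\alpha',-\alpha\otimes1)$.

Regard $\PR$ and $\PR'$ as algebras over the universal proper space
$\EG$. A homotopy between the two projections $\EG\times_M\EG\to\EG$
makes $C([0,1],\PR\otimes\PR')$ an algebra over $\EG$. Both
$(1\otimes\alpha')\circ{\rm ev}_0$ and
$(\alpha\otimes1)\circ{\rm ev}_1$ are then morphisms in
$KK^{\GR\ltimes\EG}$. The cone can be formed in that category, so it
can be chosen proper.
\end{proof}

\begin{lem}\label{lem.tube}
Let $K\subset\GR(x)$ be a compact subgroup. There is a smooth proper
$\GR$-space $X$ such that $X\to M$ is a submersion and $K$ fixes a
point of the fiber $X_x$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the set of continuous maps $\varphi:K\to\GR$ such
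that $d\circ\varphi$ is constant and $\varphi(1)$ is a unit. Since $d$
is a submersion, $\mathcal F$ is a Banach manifold near the inclusion
$\varphi_0$, and $\varphi\mapsto\varphi(1)$ is a submersion to $M$.
The group $K$ acts continuously on $\mathcal F$ by
$(k\varphi)(k')=\varphi(k'k)\varphi(k)^{-1}$, and it fixes
$\varphi_0$.

In an exponential chart centered at $\varphi_0$, each $k$ acts by a
smooth map $\psi_k$, with derivatives of each order bounded uniformly
in $k$. The derivatives $\psi_k'(0)$ therefore form a strongly
continuous representation. Bochner's average
$\int_K\psi_k'(0)^{-1}\psi_k\,dk$ is a smooth chart in which the
action is linear. The $K$-finite vectors are dense. Hence there is a
finite-dimensional invariant submanifold $W\ni\varphi_0$ on which
$\varphi\mapsto\varphi(1)$ is still a submersion.

Let $K$ act on the manifold
$\{(g,\varphi)\in\GR\times W: d(g)=\varphi(1)\}$ by
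$$
 k(g,\varphi)=(g\varphi(k)^{-1},k\varphi).
$$
This is a continuous action by diffeomorphisms, so it is smooth
\cite[Ch.~V]{MZ}. It commutes with the proper action of $\GR$ by left
translations. It is free at $(x,\varphi_0)$, hence free everywhere if
$W$ is small. Take for $X$ the quotient by $K$. The class of
$(x,\varphi_0)$ is fixed by $K\subset\GR(x)$.
\end{proof}

\begin{prop}\label{prop.Euler}
Every Lie groupoid has an Euler sequence whose fibers lie in the
triangulated subcategory generated by the commutative proper algebras.
\end{prop}

\begin{proof}
For $K$ and $X$ as in Lemma \ref{lem.tube}, the family of Dolbeault
operators on the vertical cotangent bundle defines a morphism
$\alpha_X:C_0(T^*_{vt}X)\to\one$ \cite[\S7]{EM}. Let $e_X:\one\to C_X$
be the corresponding Euler class. The Bott class at the fixed point is
a right inverse of the restriction of $\alpha_X$ to $K$. So $e_X$
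restricts to zero in $KK^K$.

Let $Y$ be proper and $\GR$-compact, and take for $K$ the stabilizer
of a point $y\in Y$. By Theorem \ref{A.Tu}(a), $p_Y^*e_X$ is an
element of $K_0((C_0(Y)\otimes C_X)\rtimes\GR)$. It vanishes on the
orbit of $y$. By continuity of $K$-theory, it vanishes on a closed
invariant neighborhood of that orbit.

Suppose that $e$ and $e'$ vanish on closed invariant sets $Y'$ and
$Y''$ of $Y$, respectively. Then the $K$-theory class of $e$ on
$Y'\cup Y''$ comes from the ideal corresponding to
$Y''\smallsetminus Y'$, on which $e'$ acts as zero. So $e\otimes e'$
vanishes on $Y'\cup Y''$. It follows that a finite product of classes
$e_X$ vanishes on $Y$. We apply this to a cofinal sequence of
$\GR$-compact subsets of $\EG$, and use Lemma \ref{lem.product}.
\end{proof}

We fix such a sequence. It restricts to an Euler sequence on every
piece, since a cocompact proper $\GR|_T$-space induces a cocompact
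proper $\GR$-space. Put $C_{(n)}=C_1\otimes\dots\otimes C_n$.

\begin{dfn}
A {\em homology theory} is a homotopy invariant, stable, half exact
functor $h$ from separable $C^*$-algebras to abelian groups that
commutes with sequential inductive limits. We write $h_*$ for the
associated two-periodic theory. The {\em obstruction groups} of a
$\GR$-algebra $A$ are
$$
 O_*(\GR;A)=\varinjlim_n\, h_*\big((C_{(n)}\otimes A)\rtimes_r\GR\big),
$$
where the connecting maps are given by the classes $e_{n+1}$. We
define $O_*(\GR|_T;\,\cdot\,)$ in the same way.
\end{dfn}

Every homology theory factors through $KK$. Theories other than
$K$-theory will be needed only for the UCT.

Choose exact triangles $\PR_n\to\one\to C_{(n)}\to\Sigma\PR_n$ with
$\PR_n$ proper, and denote their first maps by $\alpha_n$. Complete
the connecting maps $C_{(n)}\to C_{(n+1)}$ to morphisms of triangles.
Then $O_*(\GR;A)=0$ if, and only if, the $\alpha_n$ induce an
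isomorphism
\begin{equation}\label{eq.limit}
 \varinjlim_n\, h_*\big((\PR_n\otimes A)\rtimes_r\GR\big)
 \ \cong\ h_*(A\rtimes_r\GR).
\end{equation}
The next proof adapts the dual Dirac argument of \cite{KS,Tu1}.

\begin{prop}\label{prop.criterion}
If $O_*(\GR;A)=0$ for $h=K_0$, then the assembly map \eqref{eq.mu} is
an isomorphism.
\end{prop}

\begin{proof}
Let $B$ be an algebra over a proper space $Z$. For an invariant open
set $U\subset Z$ with $\GR$-compact closure, Theorem \ref{A.Tu}(a)
gives a map
$$
 K_*(B_U\rtimes\GR)\cong
 KK_*^{\GR\ltimes\overline U}(C_0(\overline U),B_U)
 \longrightarrow\Ktop_*(\GR;B).
$$
In the limit over $U$, we obtain a right inverse
$\kappa_Z:K_*(B\rtimes\GR)\to\Ktop_*(\GR;B)$ of $\mu$. By naturality
of assembly, $\kappa_Z$ is natural for morphisms in
$KK^{\GR\ltimes Z}$. For the same reason, $\kappa_Z=\kappa_{Z'}$ if
$B$ is regarded as an algebra over a proper space $Z'$ through a
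$\GR$-map $Z\to Z'$. The surjectivity of \eqref{eq.mu} follows from
\eqref{eq.limit} and the existence of $\kappa_Z$ for
$B=\PR_n\otimes A$.

Let $Y$ be proper and $\GR$-compact, and let
$\xi\in KK_*^\GR(C_0(Y),A)$ satisfy $\mu[\xi]=0$. For some $n$, the
morphism $p_Y^*\alpha_n$ has a right inverse $\theta_n$. For $m\ge n$,
let
$$
 \theta_m\in KK^{\GR\ltimes Y}(C_0(Y),\PR_m\otimes C_0(Y))
$$
be its image, and put $\xi_m=(1_{\PR_m}\otimes\xi)\circ\theta_m$. Then
$(\alpha_m\otimes1)\circ\xi_m=\xi$. By \eqref{eq.limit}, we have
$\mu[\xi_m]=0$ for some $m$.

Suppose that $\PR_m$ is an algebra over the proper space $Z$. The
class $[\theta_m]$ lies in the image of
$\kappa_Y=\kappa_{Z\times_MY}=\kappa_Z$. Since $1_{\PR_m}\otimes\xi$
comes from $KK^{\GR\ltimes Z}$, the class $[\xi_m]$ also lies in the
image of $\kappa_Z$. Hence $[\xi_m]=\kappa_Z\mu[\xi_m]=0$, and so
$[\xi]=0$.
\end{proof}

\section{Inner actions of Lie groups\label{S.inner}}

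In this section we consider almost connected Lie groups, and tensor
products are minimal. For such a group $G$ and a $G$-algebra $D$, we
put
$$
 \Phi_*(G;D)=(1-\gamma_G)\,h_*(D\rtimes_rG),
$$
where $\gamma_G$ is Kasparov's idempotent (Theorem \ref{A.Kas}) and
$h$ is any homology theory. These groups are invariant under exterior
equivalence. They take extensions to six-term exact sequences, because
$G$ is exact. By Green's imprimitivity theorem,
$\Phi_*(G;\Ind_H^GD)\cong\Phi_*(H;D)$.

We begin with the subdivision argument of \cite[\S3]{CEN}, in a form
that also applies to groupoids.

\begin{lem}\label{lem.fibers}
Let $\Psi_*$ be a functor on $\GR$-algebras that takes extensions to
natural six-term exact sequences and commutes with increasing unions
of ideals. Let $B$ be a $\GR$-algebra over $\RR^k$, with $\GR$ acting
trivially on $\RR^k$. If $\Psi_*(B_t)=0$ for all $t\in\RR^k$, then
$\Psi_*(B)=0$.
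\end{lem}

\begin{proof}
By induction we may take $k=1$. Since points contribute nothing, for
$a<t<b$ we have
$$
 \Psi_*(B_{(a,b)})\cong\Psi_*(B_{[a,b]})\cong
 \Psi_*(B_{[a,t]})\oplus\Psi_*(B_{[t,b]}).
$$
A non-zero class on $[a,b]$ would remain non-zero on a nested sequence
of halves. By continuity, it would be non-zero at their common point.
So these groups vanish, and hence so does $\Psi_*(B)$.
\end{proof}

\begin{lem}\label{lem.semidirect}
Let $Q$ be a connected Lie group of type {\rm I}, and let $K$ be a
compact Lie group acting on $Q$. If $D$ is a $Q\rtimes K$-algebra on
which $Q$ acts trivially, then $\Phi_*(Q\rtimes K;D)=0$.
\end{lem}

\begin{proof}
Let $\alpha:C_0(T^*X)\to\CC$ be the Dirac morphism of $Q\rtimes K$.
Its descent along $Q$ is a morphism
$C_0(T^*X)\rtimes_rQ\to C^*_r(Q)$ in $KK^K$ between algebras of type
I. Let $R$ be its cone. By Theorem \ref{A.boot}(a), $R$ lies in the
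localizing subcategory generated by the algebras $\Ind_L^KM_n(\CC)$.

Theorem \ref{A.Kas}(c), applied to $Q\rtimes L$, gives
$K_*^L(M_n(\CC)\otimes R)=0$ for every closed subgroup $L\subset K$
and every action of $L$ on $M_n(\CC)$. By Poincar\'e duality
\cite{EEK},
$$
 KK_*^K(\Ind_L^KM_n(\CC),R)\cong
 K_*^L\big(C_0(\fk/\fl)\otimes M_n(\CC)^{\rm op}\otimes R\big).
$$
The right-hand side vanishes, by induction on the cells of the finite
$L$-complex $(\fk/\fl)^+$. Thus $R\cong0$ in $KK^K$. For any
$Q\rtimes K$-algebra $B$, we have
$$
 (D\otimes B)\rtimes_r(Q\rtimes K)
 =\big(D\otimes(B\rtimes_rQ)\big)\rtimes K .
$$
So the descent of $1_D\otimes\alpha$ is invertible, and $\gamma$ acts
as the identity.
\end{proof}

Let $\fp$ be a perfect real Lie algebra and $\tP$ the corresponding
simply connected group. Put $P=\Ad(\tP)\subset\Aut(\fp)$. Since
perfect linear Lie algebras are algebraic, $P$ is closed and $\tP$ is
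of type I (Theorem \ref{A.boot}(b)).

\begin{teo}\label{thm.inner}
Let $G\subset\Aut(\fp)$ be a closed subgroup that contains $P$, with
$G/P$ compact. Let $\beta$ be an action of $G$ on a $C^*$-algebra $D$.
Suppose that there is a strictly continuous homomorphism $v$ from
$\tP$ to the unitary multipliers of $D$ such that
\begin{equation}\label{eq.inner}
 \beta_{\Ad_p}=\Ad v_p,\qquad \beta_g(v_p)=v_{g(p)},\qquad
 p\in\tP,\ g\in G.
\end{equation}
Then $\Phi_*(G;D)=0$.
\end{teo}

\begin{proof}
The center $Z=\ker\Ad$ of $\tP$ is a compactly generated abelian Lie
group, and $v$ maps it to central multipliers. So $D$ is a $G$-algebra
over the Lie group $\widehat Z$, on which $G$ acts through the compact
Lie group $G/P$. The orbit space $\widehat Z/G$ is finite dimensional,
so it embeds in some $\RR^k$. By Lemma \ref{lem.fibers}, we may
restrict $D$ to one orbit. Over an orbit, $D$ is induced from a
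stabilizer. We may therefore assume that $v|_Z$ is a $G$-invariant
character $\chi$.

Put $Q=(\tP\times\TT)/\{(z,\chi(z)^{-1}):z\in Z\}$. This is a
connected Lie group of type I and a central extension of $P$ by $\TT$.
The homomorphism $v$ extends to $Q$. Let $K$ be a maximal compact
subgroup of $G$, so that $G=PK$. The homomorphism
$$
 Q\rtimes K\to G,\qquad (q,k)\mapsto \Ad_q\,k,
$$
is onto and has compact kernel. Hence $\Phi_*(G;D)$ is a direct
summand of $\Phi_*(Q\rtimes K;D)$. By \eqref{eq.inner}, the map
$(q,k)\mapsto v_q$ is an exterior equivalence between the action
$(q,k)\mapsto\beta_k$ and the given action of $Q\rtimes K$. Lemma
\ref{lem.semidirect} completes the proof.
\end{proof}

\section{The Baum--Connes isomorphism\label{S.main}}

A {\em Dixmier--Douady algebra} is a $\GR$-algebra $\DR$ that consists
of the $C_0$-sections of a locally trivial bundle of elementary
$C^*$-algebras on $M$. We call a $\GR$-algebra {\em admissible} if it
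has the form $A=\DR\otimes A'$, where $\DR$ is a Dixmier--Douady
algebra and $N_x$ acts trivially on $A'_x$ for all $x$. In particular,
$C_0(M)$ is admissible.

\begin{teo}\label{thm.main}
Let $\GR$ be a Lie groupoid such that $C^*_r(\GR)$ is nuclear. Then
$$
 \mu:\Ktop_*(\GR;A)\longrightarrow K_*(A\rtimes_r\GR)
$$
is an isomorphism for every admissible algebra $A$. Moreover,
$C^*_r(\GR)$ satisfies the UCT.
\end{teo}

We fix $\GR$ and $A$ as in the theorem, and a homology theory $h$. A
piece $T$ is {\em homogeneous} if the family of Lie algebras
$(\fn_y)_{y\in T}$ is continuously isomorphic to a constant family
$T\times\fn$. Until the end of Proposition \ref{prop.homog}, we fix a
homogeneous piece and write $A$ for $A_T$.

Let $\fp$ be the universal central extension of the last term of the
derived series of $\fn$. Then $H^1(\fp,\RR)=H^2(\fp,\RR)=0$, and $\fp$
and $\fn$ have the same semisimple quotient $\fs$. Put $G=\Aut(\fp)$.
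This is a real algebraic group, so it is almost connected. The adjoint
action gives a continuous homomorphism $\HR\to G$, which in this
section we denote by $c$. Let $\tP$ and $P$ be as in Section
\ref{S.inner}. Integrating $\fp\to\fn$, we obtain a continuous family
of homomorphisms $\iota_y:\tP\to N_y$ such that
\begin{equation}\label{eq.iota}
 c(\iota_y(p))=\Ad_p,\qquad
 g\,\iota_{d(g)}(p)\,g^{-1}=\iota_{r(g)}(c(g)p),\qquad g\in\HR .
\end{equation}

\begin{lem}\label{lem.u}
There is a strictly continuous family of homomorphisms $u_y$ from
$\tP$ to the unitary multipliers of $A_y$ such that $\iota_y(p)$ acts
on $A_y$ by $\Ad u_y(p)$, and $g(u_{d(g)}(p))=u_{r(g)}(c(g)p)$ for all
$g\in\HR$.
\end{lem}

\begin{proof}
We may assume that $A=\DR$. Locally on $T$, we then have a continuous
family of projective representations of $\tP$. Since $\tP$ is
$2$-connected, the family has a continuous lift to the unitary group,
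and the multipliers of this lift are the exponentials of a continuous
family of real $2$-cocycles. By van Est's theorem, the continuous real
cohomology of $\tP$ vanishes in degrees $1$ and $2$. So the coboundary
map from $1$-cochains to $2$-cocycles is a continuous bijection of
Fr\'echet spaces, and hence a homeomorphism. We can therefore correct
the lift to a continuous family of homomorphisms. These homomorphisms
are unique, because $\tP$ is perfect. Uniqueness shows that they patch
together and are equivariant.
\end{proof}

Let $K$ be a maximal compact subgroup of $G$, and put $L=G/P$. Choose
a closed, cocompact, amenable subgroup $L'\subset L$. Let $\Pi$ be the
compact convex set of probability measures on $L/L'$, with a metric
for the weak topology. The group $L$ acts amenably on $L/L'$, and
hence on $\Pi$. The passage to probability measures is borrowed from
Higson \cite{Higson}.

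\begin{lem}\label{lem.amenable}
The groupoid $\HR$ acts amenably on $T\times G/K$. Moreover, the map
$$
 h_*(A\rtimes_r\HR)\longrightarrow
 h_*\big((A\otimes C(\Pi))\rtimes_r\HR\big)
$$
is injective.
\end{lem}

\begin{proof}
Choose a maximal compact subgroup $K'\subset\Aut(\fs)$ that contains
the image of $K$. Let $\KR\subset\HR$ be the inverse image of $K'$.
The group $\tP$ acts transitively on the contractible space
$\Aut(\fs)/K'$, so its orbit map has a continuous section. Every
$g\in\HR$ can thus be written as
\begin{equation}\label{eq.factor}
 g=\iota_{r(g)}(p(g))\,k(g),\qquad p(g)\in\tP,\quad k(g)\in\KR,
\end{equation}
with $p$ and $k$ continuous. The groupoid $\KR$ is equivalent to
$\HR\ltimes(T\times\Aut(\fs)/K')$, and so it has a Haar system
\cite{Williams}. It maps strongly surjectively onto $\Gamma_T$. The
kernel is a bundle of amenable groups, because the kernel of
$N_y\to\Aut(\fs)$ is solvable. The orbits of $\KR$ are countable. By
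Proposition \ref{prop.nuclear} and Theorem \ref{A.amen}(c),(d), $\KR$
is topologically amenable. Since $G/K$ maps equivariantly to
$\Aut(\fs)/K'$, the first statement follows.

Take a sequence of continuous, approximately invariant systems of
probability measures $(\nu_j^y)$ on the range fibers of $\KR$. Fix
$m_0\in\Pi$ and put $m_j(y)=\int c(k)m_0\,d\nu_j^y(k)$. Linear
interpolation gives a continuous family of maps $m_t:T\to\Pi$,
$t\ge1$. As $t\to\infty$,
\begin{equation}\label{eq.asymp}
 \operatorname{dist}\big(c(g)m_t(d(g)),\,m_t(r(g))\big)\to0
\end{equation}
uniformly on compact subsets of $\KR$. Since $P$ acts trivially on
$\Pi$, Equation \eqref{eq.factor} shows that the convergence is
uniform on compact subsets of $\HR$.

Consider the closed set
$$
 W=\{(y,t,m)\in T\times[1,\infty]\times\Pi:\
 t=\infty\ \mbox{ or }\ m=m_t(y)\}.
$$
Let $g\in\HR$ send $(d(g),t,m_t(d(g)))$ to $(r(g),t,m_t(r(g)))$ for
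$t<\infty$, and send $(d(g),\infty,m)$ to $(r(g),\infty,c(g)m)$. By
\eqref{eq.asymp}, this action is continuous. Let $A_W$ be the
pull-back of $A$ to $W$. The inclusion $A\to A_W$ is split by
evaluation at $t=1$. Evaluation at $t=\infty$ maps $A_W$ onto
$A\otimes C(\Pi)$, with the equivariantly contractible kernel
$C_0([1,\infty),A)$. Since $\HR$ is exact, this evaluation induces an
isomorphism on $h_*$ of the reduced crossed products. The second
statement follows.
\end{proof}

\begin{lem}\label{lem.gamma}
The idempotent $c^*\gamma_G$ acts as the identity on
$h_*(A\rtimes_r\HR)$.
\end{lem}

\begin{proof}
Let $\HR$ act on $G$ by left translations through $c$, and put
$$
 D=(A\otimes C_0(G))\rtimes_r\HR .
$$
Let $\beta$ be the action of $G$ on $D$ by right translations. The
groupoid $(\HR\times G)\ltimes(T\times G)$ is equivalent to $\HR$. So
$(A\otimes C(\Pi))\rtimes_r\HR$ is Morita equivalent to
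$(D\otimes C(\Pi))\rtimes_rG$, compatibly with the action of
$\gamma_G$. By Lemma \ref{lem.amenable}, it suffices to prove that
$\Phi_*(G;D\otimes C(\Pi))=0$.

We first check that $D$ satisfies \eqref{eq.inner}. For $p\in\tP$, the
arrows
$$
 \iota_y(x(p))^{-1}:\ (y,x)\longrightarrow(y,x\Ad_p^{-1}),\qquad
 (y,x)\in T\times G,
$$
form a global bisection of $\HR\ltimes(T\times G)$. Let $v_p$ be the
product of the corresponding unitary multiplier of $D$ and the
multiplier $(y,x)\mapsto u_y(x(p))$ of the coefficient algebra. By
\eqref{eq.iota}, conjugation by the bisection sends an arrow $(g,x)$
to $(g,x\Ad_p^{-1})$. By Lemma \ref{lem.u}, the factor $u$ cancels the
action of the bisection on the coefficients. Thus
$\Ad v_p=\beta_{\Ad_p}$. The identity $v_pv_q=v_{pq}$ follows from
$(x\Ad_q^{-1})(p)=x(q^{-1}pq)$. For $g\in G$, the identity
$\beta_g(v_p)=v_{g(p)}$ follows from $(xg)(p)=x(g(p))$.

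By Theorem \ref{A.Tu}(b), $C(\Pi)$ is a retract in $KK^L$ of a proper
$L$-algebra. Such an algebra is induced from an algebra $B$ for a
maximal compact subgroup of $L$. Let $G_1\subset G$ be the inverse
image of that subgroup. Then $\Phi_*(G;D\otimes C(\Pi))$ is a direct
summand of
$$
 \Phi_*\big(G;\Ind_{G_1}^G(D\otimes B)\big)\cong\Phi_*(G_1;D\otimes B).
$$
The quotient $G_1/P$ is compact, and $P$ acts trivially on $B$. So
this group vanishes by Theorem \ref{thm.inner}, applied to the
unitaries $v_p\otimes1$.
\end{proof}

\begin{prop}\label{prop.homog}
For a homogeneous piece, $O_*(\HR;A)=0$.
\end{prop}

\begin{proof}
A proper algebra is the closure of an increasing union of ideals that
live over $\HR$-compact proper spaces. On each of these ideals, $e_j$
acts as zero for large $j$. So $O_*(\HR;\,\cdot\,)$ vanishes on proper
algebras. By Theorem \ref{A.Tu}(b), it vanishes on algebras over
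amenable $\HR$-spaces. By Lemma \ref{lem.amenable}, it therefore
vanishes on $A\otimes C_0(T^*(G/K))$. The idempotent
$\gamma=c^*\gamma_G$ factors through this algebra, and so it acts as
zero on $O_*(\HR;A)$.

On the other hand, consider the homological functor
$$
 B\longmapsto(1-\gamma)\,h_*\big((B\otimes A)\rtimes_r\HR\big).
$$
It vanishes on $\one$ by Lemma \ref{lem.gamma}. If $Z$ is a proper
$\HR$-space, then $(Z\times G)/\HR$ is a proper $G$-space, so $Z$ has
a $c$-equivariant map to $G/K$. Hence $p_Z^*\gamma=1$, and the functor
vanishes on proper algebras. It then vanishes on each $C_{(n)}$, which
is a cone of $\PR_n\to\one$. So $\gamma$ acts as the identity on
$O_*(\HR;A)$, and this group is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Call a locally closed invariant set $F\subset M$ {\em good} if
$O_*(\GR;A_F)=0$. By Theorem \ref{thm.exact}, the functor
$O_*(\GR;\,\cdot\,)$ takes extensions to six-term exact sequences. It
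also commutes with increasing unions of ideals. Transfinite induction
gives the following principle.
\begin{quote}
$(*)$\ \ If every non-empty, locally closed, invariant subset of $F$
has a non-empty, relatively open, good subset, then $F$ is good.
\end{quote}
If $T$ is homogeneous, then $[T]$ is good, by Proposition
\ref{prop.homog} and Morita equivalence.

For any piece, the brackets define a continuous map
$b:T\to\Hom(\Lambda^2\fa,\fa)$. Suppose first that the isotropy
algebras at the points of $F$ all have isomorphic complexifications.
If $T\subset F$ is a piece, then $b(T)$ lies in the real points of one
$GL(\fa_\CC)$-orbit. The $GL(\fa)$-orbits are open in this set, and
their orbit maps have local sections. So $T$ becomes homogeneous after
shrinking $\Sigma$. By Lemma \ref{lem.pieces} and $(*)$, the set $F$
is good.

Now let $T$ be any piece, and consider the Zariski closure of
$GL(\fa_\CC)\,b(T)$. By Rosenlicht's theorem, it has a dense invariant
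open subset on which finitely many invariant regular functions
separate the orbits. This subset meets $b(T)$, so it contains $b(T)$
after shrinking $\Sigma$. The functions then define a continuous
invariant map $[T]\to\RR^k$. Its fibers are good by the previous
paragraph, so $[T]$ is good by Lemma \ref{lem.fibers}. By Lemma
\ref{lem.pieces} and $(*)$, the set $M$ is good. Proposition
\ref{prop.criterion} now shows that $\mu$ is an isomorphism.

It remains to prove the UCT. The crossed product of a commutative
proper algebra is of type I. By Proposition \ref{prop.Euler} and Lemma
\ref{lem.product}, the algebras $\PR_n\rtimes_r\GR$ lie in the
bootstrap class. So does their homotopy colimit $R$ in $KK$, which we
may therefore take to be commutative. The $\alpha_n$ give a morphism
$R\to C^*_r(\GR)$. Since \eqref{eq.limit} holds for every homology
theory $h$, this morphism is invertible in $E$-theory, by Theorem
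\ref{A.boot}(c). Both algebras are nuclear, so it is a
$KK$-equivalence.
\end{proof}

\section{Families of Lie groups and other examples\label{S.fam}}

A {\em family of Lie groups} $\GR\to B$, in the sense of \cite{NT}, is
a Lie groupoid with $d=r$. Local triviality is not assumed.

\begin{teo}\label{thm.family}
Let $\GR\to B$ be a family of Lie groups whose component groups are
amenable, and let $\DR$ be a Dixmier--Douady algebra for $\GR$.
\begin{enumerate}
\item[(i)] $C^*_r(\GR)$ is a continuous field with fibers
$C^*_r(\GR_b)$, and it satisfies the UCT.
\item[(ii)] The map
$\mu:\Ktop_*(\GR;\DR)\to K_*(\DR\rtimes_r\GR)$ is an isomorphism.
\item[(iii)] Suppose that the fibers are almost connected and that
$\KR\subset\GR$ is a smooth bundle of maximal compact subgroups. Let
$\fk\subset\fg$ be the corresponding bundles of Lie algebras. Then
Dirac induction is an isomorphism
$$
 K_*\big((C_0((\fg/\fk)^*)\otimes\DR)\rtimes\KR\big)
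 \ \cong\ K_*(\DR\rtimes_r\GR).
$$
\end{enumerate}
\end{teo}

\begin{proof}
Condition (ii) of Proposition \ref{prop.nuclear} holds, so Theorems
\ref{thm.exact} and \ref{thm.main} apply. The norms of the regular
representations are always lower semicontinuous in $b$, and exactness
makes them upper semicontinuous. This proves (i) and (ii).

For (iii), put $X=\GR/\KR$. Up to Morita equivalence, Dirac induction
is the descent of $\alpha_X\otimes1_\DR$, where $\alpha_X$ is as in
the proof of Proposition \ref{prop.Euler}. By Theorem \ref{A.Kas}(c),
the crossed product of each fiber of the cone $C_X\otimes\DR$ has zero
$K$-theory. We embed $B$ in some $\RR^k$ and apply Lemma
\ref{lem.fibers}, using the exactness of $\GR$.
\end{proof}

Suppose, for instance, that $\fg/\fk$ has rank $q$ and carries a
$\KR$-equivariant spin$^c$ structure. The Thom isomorphism then gives
$$
 K_i(C^*_r(\GR))\cong K_{i+q}(C^*(\KR)).
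$$
The right-hand side is identified in \cite{NT} with a twisted
$K$-theory group of the representation covering $\widehat\KR\to B$.

\begin{cor}
Theorem \ref{thm.main} applies to every Lie groupoid whose manifolds
and structure maps are semi-algebraic. In particular, it applies to
every real algebraic Lie groupoid.
\end{cor}

\begin{proof}
The isotropy groups are semi-algebraic, so they have finitely many
components. An orbit is semi-algebraic, so it has non-empty interior
in its closure. This interior is invariant, so the orbit is locally
closed. Condition (ii) of Proposition \ref{prop.nuclear} therefore
holds.
\end{proof}

Finally, we show that Theorem \ref{thm.main} fails for longitudinally
smooth groupoids, even when the $C^*$-algebra is of type I. The
argument is that of \cite{HLS}.

\begin{example}\label{ex.counter}
Let $S=SL(3,\RR)$. Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be
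cocompact lattices, normal in $\Lambda_1$, with trivial intersection.
Let $M$ be the one-point compactification of
$\bigsqcup_nS/\Lambda_n$. Let $\GR$ be the quotient of $S\ltimes M$ by
the stabilizers of all points other than $\infty$. For large $n$, a
given compact subset of $S$ contains no non-trivial element of any
conjugate of $\Lambda_n$. So $\GR$ is a locally compact Hausdorff
groupoid, with smooth fibers and a Haar system. It is the pair
groupoid over each $S/\Lambda_n$ and the group $S$ over $\infty$.
Hence $C^*(\GR)$ is an extension of $C^*(S)$ by a direct sum $J$ of
algebras of compact operators, and it is of type I.

Let $p\in C^*_r(\GR)$ be the image of the Kazhdan projection of $S$.
It has rank one on each $L^2(S/\Lambda_n)$, and it maps to zero in
$C^*_r(S)$. Suppose that $[p]=\mu(\xi)$. The assembly map of $S$ is
injective, so $\xi$ restricts to zero over $\infty$. The image of
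$\xi$ in $K_0(C^*(\GR))$ then comes from $K_0(J)$, and so it has rank
zero on $L^2(S/\Lambda_n)$ for large $n$. This is a contradiction.
Thus $\mu$ is not surjective.
\end{example}

\section{Appendix}

We collect here the results quoted in the text. A groupoid is {\em
measurewise amenable} if it is amenable for every quasi-invariant
measure. A homomorphism is {\em strongly surjective} if it is onto on
units and maps range fibers onto range fibers.

\begin{teo}[Anantharaman-Delaroche and Renault \cite{ADR}]
\label{A.amen}\
\begin{enumerate}
\item[(a)] Measurewise amenability is invariant under equivalence and
passes to action groupoids. It can be checked on the fibers of an
invariant Borel map to a standard Borel space {\rm(Chapters 3, 5)}.
\item[(b)] A measured groupoid is amenable if, and only if, its orbit
relation and almost all its isotropy groups are amenable
{\rm(5.3.33)}.
\item[(c)] If a strongly surjective Borel homomorphism has measurewise
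amenable kernel and target, then its source is measurewise amenable
{\rm(5.3.14)}.
\item[(d)] A measurewise amenable, locally compact groupoid with a
Haar system and countable orbits is topologically amenable
{\rm(3.3.7)}.
\item[(e)] Full and reduced crossed products by a measurewise amenable
groupoid coincide {\rm(\S6.1)}.
\item[(f)] A measured groupoid with countable fibers is amenable if
its von Neumann algebra is injective {\rm(\S6.2)}.
\end{enumerate}
\end{teo}

Let $\GR$ be a second countable, locally compact Hausdorff groupoid
with a Haar system. The category $KK^\GR$ of Le Gall \cite{LeGall} is
triangulated, and tensor products, pull-backs, and descent preserve
exact triangles (see \cite{PY}). By definition,
$\Ktop_*(\GR;A)=\varinjlim KK_*^\GR(C_0(Y),A)$, where $Y$ runs over
the $\GR$-compact subsets of $\EG$.

\begin{teo}[Tu]\label{A.Tu}\
\begin{enumerate}
\item[(a)] If $Y$ is proper and $\GR$-compact and $B$ is an algebra
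over $Y$, then the assembly map
$KK_*^{\GR\ltimes Y}(C_0(Y),B)\to K_*(B\rtimes\GR)$ is an isomorphism
{\rm\cite[\S6]{Tu1}}.
\item[(b)] If $\GR$ is topologically amenable, then $\one$ is a
retract in $KK^\GR$ of a proper algebra {\rm\cite{Tu2}}. Hence, for
any $\GR$, an algebra over an amenable $\GR$-space is a retract of a
proper algebra.
\end{enumerate}
\end{teo}

\begin{teo}\label{A.Kas}
Let $G$ be an almost connected Lie group and $K$ a maximal compact
subgroup. Then $G$ is exact, and $X=G/K$ is a universal proper
$G$-space. Moreover:
\begin{enumerate}
\item[(a)] The Dirac morphism $\alpha:C_0(T^*X)\to\CC$ has a left
inverse $\eta$ in $KK^G$ such that the idempotent
$\gamma_G=\alpha\circ\eta$ satisfies $p_X^*\gamma_G=1$
{\rm\cite{Kasparov}}.
\item[(b)] A homomorphism $H\to G$ of such groups with compact kernel
and closed image pulls $\gamma_G$ back to $\gamma_H$
{\rm\cite{Kasparov}}.
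\item[(c)] For any action of $G$ on an elementary $C^*$-algebra $D$,
the idempotent $\gamma_G$ acts as the identity on $K_*(D\rtimes_rG)$
{\rm\cite{CEN}}.
\end{enumerate}
\end{teo}

\begin{teo}\label{A.boot}\
\begin{enumerate}
\item[(a)] Let $K$ be a compact Lie group. Every $K$-algebra of type
{\rm I} lies in the localizing subcategory of $KK^K$ generated by the
algebras $\Ind_L^KM_n(\CC)$, where $L\subset K$ is a closed subgroup
acting in any way on $M_n(\CC)$ {\rm\cite[Theorem 3.10]{DEM}}.
\item[(b)] A connected Lie group that is locally isomorphic to a real
linear algebraic group is of type {\rm I}
{\rm\cite{Dixmier,Pukanszky}}.
\item[(c)] A morphism of separable $C^*$-algebras that is inverted by
every homology theory, in the sense of Section \ref{S.Euler}, is
invertible in $E$-theory {\rm\cite{BD}}.
\end{enumerate}
\end{teo}

\end{document}
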